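# Surface transitions of the semi-infinite Potts model up to the bulk transition point: layering and wetting

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the semi-infinite Potts model, for $d\ge3$ and fixed large $q$, throughout the disordered bulk phase. The first-order surface transition persists up to the bulk transition point, where it becomes a first-order transition to complete wetting. For all stronger surface couplings, the extraordinary transition is an infinite sequence of layering transitions.

**Key words:** Potts model, surface transitions, wetting, layering.

## 1 Introduction and definitions

### 1.1 Introduction

The surface of a ferromagnet can order before the bulk does if the surface coupling $K$ is large enough compared with the bulk coupling $J$. Lipowsky [Li] obtained the mean field diagram of this phenomenon for the $q$-state Potts model. Dobrovolny, Laanait and Ruiz proved for large $q$ that there is a first-order surface transition, both under a disordered bulk [DLR1] and under an ordered one [DLR2].

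The expansion of [DLR1] stays far from the bulk transition point $J_c$. Its Peierls constant is small only if $e^J-1<10^{-8}q^{1/d}$, whereas $e^{J_c}\sim q^{1/d}$. Near $J_c$, ordered films of every thickness compete. From this degeneracy of the ground states, [DLR1, §2.2] conjectured that the extraordinary transition, in which the bulk orders under an ordered surface, takes place by layering.

The rigorous results on wetting and layering known to us concern other settings. For the semi-infinite Ising model, see Fröhlich and Pfister [FP] and Basuev [Ba], who obtained infinitely many layering transitions. For solid-on-solid interfaces, see [DM, CM, La]. For the Potts model, [CGL] treats a low temperature interface above a floor, and [DGO] treats interfacial wetting in two dimensions.

Here we fix $q$ and cover the whole interval $0\le J\le J_c$. We continue the surface transition line to $J_c$ and show that its endpoint is exactly the threshold for complete wetting. We then prove the layering conjecture, on the disordered side, for every surface coupling above this endpoint.

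We use no surface expansion. A Peierls bound valid for all couplings makes each layer almost ordered or almost disordered. Such a forbidden gap produces jumps, as in [KS]. The main step is to compare the surface with a wall of frozen spins, although no stochastic ordering is available in the required direction. We do so by trading surface coupling for a surface field, at a rate that keeps the surface ordered but cannot thicken the film.

The results are summarized in the next subsection. Section 2 contains monotonicity and bulk estimates. Section 3 treats the surface transition, and Section 4 layering and wetting. The Peierls bound is proved in the Appendix.

### 1.2 Surface free energy and film thickness

Let $d\ge3$, $\mathbb L=\mathbb Z^{d-1}\times\{0,1,\dots\}$ and $\mathbb L_k=\{x:x_d=k\}$. The spins take values in $\{0,\dots,q-1\}$. With the inverse temperature absorbed in the couplings,
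$$-H=\sum_{\langle x,y\rangle}K_{xy}\,\delta(\sigma_x,\sigma_y)+h\sum_{x\in\mathbb L_0}\delta(\sigma_x,0).$$
Here $K_{xy}=K\ge0$ for bonds inside $\mathbb L_0$, and $K_{xy}=J\ge0$ otherwise. The horizontal coupling of layer $k$ is denoted $K^{(k)}$. The field $h\ge0$ is only a tool: the theorems concern $h=0$.

For finite $\Omega\subset\mathbb L$, the free partition function $Z^{\rm f}(\Omega)$ involves the bonds inside $\Omega$ and no field. The ordered one, $Z^{\rm o}(\Omega)$, involves the field and all bonds meeting $\Omega$, with $\sigma=0$ on $\mathbb L\setminus\Omega$. Let $\mu^{\rm f}$ and $\mu^{\rm o}$ be the infinite volume states, and put
$$m_k(J,K,h)=\mu^{\rm o}(\sigma_x=0)\quad(x\in\mathbb L_k),\qquad e^p=\mu^p(\sigma_x=\sigma_y)\quad(\langle x,y\rangle\subset\mathbb L_0),$$
where $p\in\{{\rm f},{\rm o}\}$. A layer is *ordered* in a state $\mu$ if $\mu(\sigma_x=0)\ge\frac12$ there, and *disordered* otherwise. The *film thickness* $N(\mu)\le\infty$ is the index of the first disordered layer. We write $N(J,K,h)=N(\mu^{\rm o})$.

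Let $\Sigma=[-L,L]^{d-1}$ and $\Omega=\Sigma\times[0,M]$. The surface free energy of [DLR1] is
$$g_{\rm f}=-\lim_{L\to\infty}\frac1{|\Sigma|}\lim_{M\to\infty}\ln\frac{Z^{\rm f}(\Omega)}{Z^{\rm f}(\Omega\setminus\mathbb L_0)}=-\ln(q-1+e^J)-(d-1)\int_0^Ke^{\rm f}(J,K')\,dK'.$$
The second expression follows by summing out the surface spins at $K=0$ and integrating in $K$.

We use the following facts on the model in $\mathbb Z^d$ for large $q$; see [KS], [LMMRS] and [Gr, §7.5].

- **(B1)** $dJ_c=\ln q+o(1)$.
- **(B2)** For $J<J_c$, the wired random cluster measure has no infinite cluster.
- **(B3)** At $J_c$, the event $\sigma_x=0$ has probability $1-o(1)$ in the ordered state. In the free state, two neighbours agree with probability $o(1)$.

Throughout, $C$ and $c$ are positive constants depending only on $d$, and $o(1)$ tends to $0$ as $q\to\infty$, uniformly in all couplings and volumes. We assume $q\ge q_0(d)$ and set
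$$\varepsilon=q^{-1/16},\qquad\lambda=q^{-(d-1)/d}.$$
Theorems 3.4 and 4.5 below give the following.

**Corollary 1.1.** *Let $h=0$. There is a continuous nonincreasing function $K_t$ on $[0,J_c]$, with $(d-1)K_t=\ln q+o(1)$, such that the following holds with $K_w=K_t(J_c)$.*

**(i)** *For every $J\le J_c$, the derivative $\partial g_{\rm f}/\partial K$ jumps at $K_t(J)$:*
$$e^{\rm f}\le Cq^{-1/2}\quad\text{for }K\le K_t(J),\qquad e^{\rm f}\ge1-C/q\quad\text{for }K>K_t(J).$$

**(ii)** *Let $J=J_c$. For $K\le K_w$, the two-point function of $\mu^{\rm f}$ decays exponentially. For $K>K_w$ wetting is complete: on every bond of $\mathbb L$,*
$$\mu^{\rm f}(\sigma_x=\sigma_y)=\mu^{\rm o}(\sigma_x=\sigma_y)\ge1-2\varepsilon.$$

**(iii)** *For every $K>K_w$ there is a strictly increasing sequence $J_n(K)$, $n\ge n_0(K)$, such that for $J_n(K)\le J<J_{n+1}(K)$,*
$$m_k\ge1-\varepsilon\quad(k\le n),\qquad m_k\le\varepsilon\quad(k>n).$$
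*Moreover $(c\lambda)^{n+1}\le J_c-J_n(K)\le(C\lambda)^n\ln q$.*

The film thus grows one layer at a time, and its thickness diverges like $|\ln(J_c-J)|$.

## 2 Monotonicity and bulk estimates

### 2.1 Two monotone representations

Let $\phi^{\rm f}$ and $\phi^{\rm o}$ be the free and wired Fortuin–Kasteleyn (FK) measures, with bond weights $e^{K_b}-1$. We refer to [Gr] for their standard properties. A bond $b=\langle x,y\rangle$ is open with probability
$$\phi^p(b)=(1-e^{-K_b})\,\mu^p(\sigma_x=\sigma_y).\tag{2.1}$$

The probabilities of $\{\sigma_x=\sigma_y\}$ and of $\{\sigma\equiv0\text{ on }S\}$ are expectations of increasing functions of the bonds. They are therefore nondecreasing in $J,K,h$. They increase with the volume under free boundary conditions and decrease under ordered ones. Hence they are lower semicontinuous in the parameters for $\mu^{\rm f}$, and upper semicontinuous for $\mu^{\rm o}$. In particular, $N(J,K,h)$ is nondecreasing and upper semicontinuous.

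Next put $\eta_x=\delta(\sigma_x,0)$ and $D=\{x:\eta_x=0\}$. On a finite graph with fields $h_x$, the weight of $\eta$ is
$$\exp\Big\{\sum K_{xy}\eta_x\eta_y+\sum h_x\eta_x\Big\}\,Z_{q-1}(D),\tag{2.2}$$
where $Z_{q-1}$ is the free partition function with $q-1$ colours. The increment $\ln Z_{q-1}(D\cup\{x\})-\ln Z_{q-1}(D)$ increases with $D$, as one sees by switching on the bonds at $x$ gradually. So $\ln Z_{q-1}$ is supermodular, and (2.2) satisfies the FKG lattice condition; see [Ch, Hä]. As usual, the law of $\eta$ under ordered boundary conditions then decreases stochastically with the volume. Its limit is ergodic under horizontal translations.

A *limit state* at $\pi=(J,K,h)$ is a weak limit of states $\mu^{\rm o}_{\pi_i}$ with $\pi_i\to\pi$. This includes $\mu^{\rm o}_\pi$ itself. A limit state is a horizontally translation invariant Gibbs state at $\pi$. By comparison with finite volumes, its $\eta$-marginal is dominated by that of $\mu^{\rm o}_\pi$.

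The choice $K=h=J$ describes a bulk system resting on a wall of frozen spins. Put $N^*(J)=N(J,J,J)$. Conditioning on $\eta\equiv1$ on $\mathbb L_0$ gives $m_{k+1}(J,K,h)\le m_k(J,J,J)$. In particular $m_k(J,J,J)$ is nonincreasing in $k$, and
$$\text{for all }K,h,\text{ every layer }k>N^*(J)\text{ is disordered.}\tag{2.3}$$
By (B2), $N^*(J)<\infty$ for $J<J_c$. By (B3), $N^*(J_c)=\infty$, because the state above a frozen wall dominates the ordered bulk state.

### 2.2 Bulk partition functions

For finite $\Gamma\subset\mathbb Z^d$, let $\partial\Gamma$ be the set of bonds of $\mathbb Z^d$ leaving $\Gamma$, and $\partial^+\Gamma$ the set of their outer endpoints. Let $Q_J(\Gamma)$ be the free bulk partition function, and $f(J)$ the limit of $|\Gamma|^{-1}\ln Q_J(\Gamma)$ along cubes. Put $f_c=f(J_c)$. Let $\widetilde Q_J(\Gamma)$ be the ordered bulk partition function divided by the weight of $\sigma\equiv0$. It is nonincreasing in $J$.

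**Lemma 2.1.** *For every finite $\Gamma$,*
$$-o(1)|\partial\Gamma|\le\ln Q_{J_c}(\Gamma)-f_c|\Gamma|\le0,\qquad-o(1)|\partial\Gamma|\le\ln\widetilde Q_{J_c}(\Gamma)-(f_c-dJ_c)|\Gamma|\le0.$$
*In particular, taking a single site, $dJ_c\le f_c\le\ln q+o(1)$.*

**Proof.** We use a standard fact. Let $G$ be a translation invariant supermodular set function with $G(\emptyset)=0$, and let $g$ be the limit of $G(\Gamma)/|\Gamma|$ along cubes. Then $G(\Gamma)\le g|\Gamma|$ for all $\Gamma$. Indeed, when sites are added in lexicographic order, each increment is at most its limiting value for a full lexicographic past. Cubes show that this value is $g$.

The function $\ln Q$ is supermodular as above. So is $\ln\widetilde Q$, whose increment at $x$ is minus the logarithm of the probability of $\eta_x=1$ in the enlarged volume. This proves the upper bounds.

For the lower bounds, consider the bulk measures at $J_c$ and put
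$$G_1(\Gamma)=\ln\phi^{\rm f}(\text{all bonds meeting }\Gamma\text{ are closed}),\qquad G_2(\Gamma)=\ln\mu^{\rm o}(\eta\equiv1\text{ on }\Gamma).$$
Both are supermodular by the lattice conditions. The Markov property gives
$$\phi^{\rm f}(\partial\Gamma\text{ closed})=q^{-|\Gamma|}Q_{J_c}(\Gamma)e^{G_1(\Gamma)},\qquad\mu^{\rm o}(\eta\equiv1\text{ on }\partial^+\Gamma)=\widetilde Q_{J_c}(\Gamma)e^{G_2(\Gamma\cup\partial^+\Gamma)}.$$
By FKG and (B3), the left sides lie between $e^{-o(1)|\partial\Gamma|}$ and $1$. Along cubes this identifies $g_1=\ln q-f_c$ and $g_2=dJ_c-f_c$. It remains to insert $G_1(\Gamma)\le g_1|\Gamma|$ and $G_2(\Gamma\cup\partial^+\Gamma)\le G_2(\Gamma)\le g_2|\Gamma|$. ∎

We also need a sum rule, obtained by freezing one more layer. Related devices appear for the Ising model in [FP, Bo]. For $K=J$, raising $h$ from $J$ to $\infty$ turns $\widetilde Q_J(\Sigma\times[0,M])$ into $\widetilde Q_J(\Sigma\times[1,M])$. The logarithm of their ratio is thus the integral over $h\ge J$ of the mean number of nonzero surface spins. Divide by $|\Sigma|$ and let $L,M\to\infty$; the integrand is dominated by $qe^{2dJ-h}$. Summing these increments over the layers gives
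$$f(J)-dJ=\int_J^\infty\big(1-m_0(J,J,h)\big)\,dh.$$

By (B3), the slopes of $f$ on $[0,J_c]$ lie between $0$ and $o(1)$. Subtract the sum rules at $J'<J\le J_c$. The range $h\in[J',J]$ contributes at most $J-J'$, so
$$J-J'\le\int_J^\infty\big[m_0(J,J,h)-m_0(J',J',h)\big]\,dh\le d\,(J-J').\tag{2.4}$$

### 2.3 Free and ordered boundary conditions

**Lemma 2.2.** *Let $h=0$, $J<J_c$ and $K'<K$. Then $\phi^{\rm o}_{J,K'}(b)\le\phi^{\rm f}_{J,K}(b)$ for surface bonds $b$. If also $J'<J$, then $\phi^{\rm o}_{J',K'}(b)\le\phi^{\rm f}_{J,K}(b)$ for all bonds.*

A more general almost everywhere uniqueness theorem, in the presence of a surface field, is proved in [GKPPS].

**Proof.** Fix $R\ge0$, and multiply by $e^{-u}$ the weights of the bonds contained in layers $0,\dots,R$. Let $\rho^p(u)$ be the mean number of these bonds that are open, per surface site, in the resulting measure $\phi^p_u$.

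Take $M>R$. Let $\phi$ be the unmodified free measure on $\Sigma\times[0,2M]$, and $\phi'$ the same measure with its top layer wired. Let $X$ count the open bonds in layers $0,\dots,R$. Let $E$ be the event that no site of height $M$ is connected to the top. By FKG and (B2), $\phi'(E)\ge(1-\delta_M)^{|\Sigma|}$, where $\delta_M\to0$ as $M\to\infty$.

Given the cluster of the top, the rest of the box carries a free measure, which is dominated by $\phi$. Hence, for $u>0$,
$$\phi'(e^{-uX})\ge(1-\delta_M)^{|\Sigma|}\,\phi(e^{-uX}).$$
Wiring the sides as well changes the logarithm of the left side by $O(L^{d-2})$. Write both logarithms as integrals of their $u$-derivatives, compare with infinite volume, and let $L\to\infty$. This gives
$$\int_0^u\big(\rho^{\rm o}(s)-\rho^{\rm f}(s)\big)\,ds\le-\ln(1-\delta_M).$$
Letting $M\to\infty$, we get $\phi^{\rm o}_u(b)=\phi^{\rm f}_u(b)\le\phi^{\rm f}_{J,K}(b)$ for almost every $u>0$ and every modified bond. Now take $u$ small, with $R=0$ for the first claim and $R$ large for the second. ∎

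## 3 Surface transition in the whole disordered regime

### 3.1 Contours

For a finite set $B$ of oriented horizontal bonds, let $E_B$ be the event that $\eta_x=1$ and $\eta_y=0$ for all $(x,y)\in B$.

**Proposition 3.1 (Peierls bound).** *For all $J,K,h\ge0$ and every limit state $\mu$,*
$$\mu(E_B)\le\exp\Big\{-\frac12\sum_{b\in B}K_b\Big\}.$$

The proof is given in the Appendix.

From now on we assume $J\le J_c$, and either $h\le J_c$ or $K\ge(\ln q)/8d$. If $K^{(k)}<(\ln q)/8d$, the couplings and field at a site $x\in\mathbb L_k$ add up to at most $\frac56\ln q+o(1)$. Then $\eta_x=1$ has conditional probability at most $q^{-1/8}$, whatever the other spins. Using this in such layers and Proposition 3.1 in the others, we obtain in all cases
$$\mu(E_B)\le q^{-|B|/16d}.\tag{3.1}$$

The *contour* of a finite connected subset of a layer is the set of horizontal bonds leaving it after its holes have been filled. We use the following elementary facts on its length $v$.

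- At most $C^v$ filled sets with contour length $v$ contain a given site.
- Such a set has at most $v^2$ sites and diameter less than $v$.
- Every nonempty finite subset of a layer has at least $2d-2$ outgoing horizontal bonds. If it has two or more sites, it has at least $4d-6$. To see this, count the coordinate lines meeting the set.

**Lemma 3.2.** *Let $\mu$ be a limit state. In each layer one value of $\eta$, the minority value, has almost surely only finite clusters within the layer. A given site carries it with probability at most $\varepsilon$.*

*If $K^{(k)}\ge(\ln q)/8d$, this probability is at most $(1+o(1))e^{-(d-1)K^{(k)}}$ in layer $k$. Two given neighbours in that layer both carry the minority value with probability at most $Ce^{-(2d-3)K^{(k)}}$.*

**Proof.** First take $\mu=\mu^{\rm o}$. If both values had infinite clusters in a layer, the bonds with unequal values would contain an infinite set connected through unit squares [Ti]. This is excluded by (3.1) and the usual counting. By ergodicity, one fixed value has only finite clusters. Summing (3.1), or Proposition 3.1, over the contour of the cluster gives the stated bounds. It also gives a uniform exponential tail for the diameter of the cluster. These are bounds on local events, so they pass to limit states. ∎

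We call the minority clusters within a layer *patches*. A *tree* is a finite family of distinct patches, lying in layers of the same type, that is spanned by a tree graph of degree at most $4$. Each edge of this graph must join two patches linked by a vertical bond. Distinct patches have disjoint contours.

Given a site of a tree and its total contour length $v$, there are at most $C^v$ possibilities for its contours. Indeed, the graph and the individual lengths $v_i$ can be chosen in $C^v$ ways. Each filled patch then has at most $C^{v_i}$ shapes, and offers at most $(2v_i^2)^4$ choices of attachment sites.

A path of minority sites yields a chain of distinct patches. Hence, within any block of consecutive layers of the same type,
$$\mu(\text{a minority path joins }x\text{ to distance }R)\le\sum_{v\ge R}(Cq^{-1/16d})^v\le e^{-R}\qquad(R\ge1).\tag{3.2}$$
Distances are taken in the supremum norm.

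### 3.2 The free energy of a film

**Lemma 3.3.** *Let $J<J_c$ and $K,h\le\ln q$. If $k,\dots,k+r$ is a maximal block of ordered layers of $\mu^{\rm o}$, then $k=0$ and*
$$r\,(J_c-J)\le(d-1)K+h-\ln q+o(1).\tag{3.3}$$

**Proof.** Let $\Lambda=\Sigma\times[k,k+r]$. Consider the sites over $\Sigma$ in the layers $k-1$ (if $k\ge1$), $k$, $k+r$ and $k+r+1$. Let $E$ be the event that at most $8\varepsilon|\Sigma|$ of them carry the minority value. Markov's inequality gives $\mu^{\rm o}(E)\ge\frac12$.

Condition on the spins outside $\Lambda$. The conditional partition function is at least $Z^{\rm f}(\Lambda)$. On $E$, at most $16\varepsilon|\Sigma|$ vertical bonds leaving $\Lambda$ join equal spins.

Now set all spins in the bottom and top layers of $\Lambda$ to $0$. On $E$, this changes the weight by a factor at most $q^{C\varepsilon|\Sigma|}$, and each image has at most $\sum_{j\le8\varepsilon|\Sigma|}\binom{2|\Sigma|}jq^j$ preimages. Since $\varepsilon\ln q=o(1)$, we obtain
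$$\ln Z^{\rm f}(\Lambda)\le\ln Y+o(1)|\Sigma|.\tag{3.4}$$
Here $Y$ is the total weight, counting internal bonds and the field, of the configurations in $\Lambda$ that vanish on these two layers. Here and below we drop lateral terms $O(L^{d-2})$.

With $\Lambda'=\Sigma\times[k+1,k+r-1]$, possibly empty,
$$\ln Y=\big((d-1)K^{(k)}+h\mathbf 1_{k=0}+drJ\big)|\Sigma|+\ln\widetilde Q_J(\Lambda').$$
For couplings in $[J,J_c]$, the ordered measure on $\Lambda'$ gives $x\in D$ probability at most $\varepsilon$, by monotonicity. Integrating in the coupling and using Lemma 2.1,
$$\ln\widetilde Q_J(\Lambda')\le\big(f_c-dJ_c+2d\varepsilon(J_c-J)\big)\,r|\Sigma|.$$

To bound $Z^{\rm f}(\Lambda)$ from below, delete the bonds meeting its bottom layer. Then (B3), integration in the coupling and Lemma 2.1 give
$$\ln Z^{\rm f}(\Lambda)\ge\big(\ln q+rf_c-o(1)\,r(J_c-J)-o(1)\big)|\Sigma|.$$
Inserting these bounds in (3.4) yields
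$$(d-o(1))\,r(J_c-J)\le(d-1)K^{(k)}+h\mathbf 1_{k=0}-\ln q+o(1).$$
For $k\ge1$ the right side is negative by (B1). So $k=0$, and (3.3) follows. ∎

### 3.3 The transition line

**Theorem 3.4.** *Let $h=0$. There is a continuous nonincreasing function $K_t$ on $[0,J_c]$, with $(d-1)K_t=\ln q+o(1)$, such that:*

**(i)** *for $J<J_c$, all $m_k$ equal $1/q$ if $K<K_t(J)$, while $m_0\ge1-C/q$ if $K\ge K_t(J)$;*

**(ii)** *for $J\le J_c$ and $K\le K_t(J)$,*
$$e^{\rm f}\le Cq^{-(d-2)/(d-1)},\qquad0\le\mu^{\rm f}(\sigma_x=\sigma_y)-1/q\le qe^{-|x-y|};$$

**(iii)** *for $J\le J_c$ and $K>K_t(J)$, $e^{\rm f}\ge1-C/q$.*

**Proof.** For $J<J_c$, let $K_t(J)$ be the least $K$ for which the surface is ordered in $\mu^{\rm o}$. Define $K_t(J_c)$ as the limit of this nonincreasing function.

Always $m_0\ge1/q$. By Lemma 3.2, a disordered surface therefore requires $(d-1)K\le\ln q+o(1)$. Lemma 3.3 at $K=K_t$ gives the opposite bound on $K_t$. For $K\ge K_t$, Lemma 3.2 now gives $m_0\ge1-C/q$, and hence $e^{\rm o}\ge1-C/q$.

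Let $J<J_c$ and $K<K_t$. By (2.3) and Lemma 3.3, no layer is ordered. By (3.2), the spins $0$ do not percolate, so $\phi^{\rm o}$ has no infinite cluster. Thus $\mu^{\rm o}$ is symmetric in the colours, which completes (i).

A finite FK cluster receives the colour $0$ with probability $1/q$, so (3.2) gives $\phi^{\rm o}(x\leftrightarrow y)\le qe^{-|x-y|}$. Moreover, for $K$ just below $K_t$,
$$e^{\rm o}=q\,\mu^{\rm o}(\eta_x=\eta_y=1)\le Cqe^{-(2d-3)K}\le Cq^{-(d-2)/(d-1)}.$$
By monotonicity this holds for all $K<K_t$. Both bounds pass to the free state, and then to $K=K_t$ and $J=J_c$ by lower semicontinuity. This proves (ii).

For $J<J_c$, statement (iii) follows from (2.1) and Lemma 2.2 by letting $K'\uparrow K$. For $J=J_c$ it follows by monotonicity.

Finally, in the region $J<J_c$, the set $\{K\ge K_t(J)\}=\{m_0\ge\frac12\}$ is closed, and $\{K>K_t(J)\}=\{e^{\rm f}>\frac12\}$ is open. So $K_t$ is continuous. ∎

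## 4 Layering and wetting

### 4.1 Droplets

For $n\ge1$ let $J_n=\min\{J:N^*(J)\ge n\}\le J_c$. Lemma 3.3 with $K=h=J$, together with (B1), gives
$$N^*(J)\,(J_c-J)=o(1)\qquad\text{for }J_1\le J<J_c.\tag{4.1}$$
In particular $dJ=\ln q+o(1)$ on $[J_1,J_c]$.

Put $\kappa=(d-1)K+h-\ln q$. We call $(J,K,h)$ *admissible* if
$$J_1\le J\le J_c,\qquad J\le K\le K_t(J),\qquad\kappa\ge-1.$$

**Lemma 4.1.** *Let $(J,K,h)$ be admissible. Let $\Gamma$ be a finite subset of the layers $k<N^*(J)$, and put $A=\Gamma\cap\mathbb L_0$. Then*
$$\frac{Z^{\rm f}(\Gamma)}{Z^{\rm o}(\Gamma)}\le C^{|\partial\Gamma|}\exp\Big\{-\kappa|A|-\frac12\sum_{b\in\partial\Gamma}K_b\Big\},$$
*with the convention $K_b=J$ for bonds pointing out of $\mathbb L$.*

**Proof.** By Theorem 3.4(ii), lowering the surface coupling from $K$ to $J$ changes $\ln Z^{\rm f}(\Gamma)$ by at most $|A|$. Lemma 2.1 then gives
$$\ln Z^{\rm f}(\Gamma)\le f_c|\Gamma|+|A|.$$
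In $Z^{\rm o}(\Gamma)$, keep only the configurations vanishing on $A$. This gives
$$\ln Z^{\rm o}(\Gamma)\ge dJ|\Gamma\setminus A|+(\ln q+\kappa)|A|+\frac12\sum_{b\in\partial\Gamma}K_b+\ln\widetilde Q_{J_c}(\Gamma\setminus A).$$
Apply Lemma 2.1, noting that $|A|$ and $|\partial(\Gamma\setminus A)|$ are at most $|\partial\Gamma|$. The only volume term left in the difference is $d(J_c-J)|\Gamma\setminus A|$. It vanishes at $J_c$. For $J<J_c$ it is at most $|\partial\Gamma|$ by (4.1), since $|\Gamma|\le N^*(J)|\partial\Gamma|$. ∎

### 4.2 Coexisting films

The next estimate says that two coexisting films of different thickness differ at the surface mainly by isolated defects. Put
$$\lambda_0=qe^{-2(d-1)K-h}=e^{-(d-1)K-\kappa},\qquad\lambda_k=qe^{-(2d-1)J}=(1+o(1))\lambda\quad(k\ge1).$$

**Proposition 4.2.** *Let $(J,K,h)$ be admissible, with $\kappa\le J/3$. Let $\mu$ be a limit state at this point with $1\le n=N(\mu)<N(\mu^{\rm o})$. Write $\Delta=\mu-\mu^{\rm o}$, and $a_k=\Delta(x\in D)$ for $x\in\mathbb L_k$. Then, for every surface bond $\langle x,y\rangle$,*
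$$a_0\ge\frac12\prod_{k<n}\frac{\lambda_k}4,\qquad\Delta(\sigma_x\ne\sigma_y)=(2+o(1))\,a_0.$$

**Proof.** By (2.3), $n\le N^*(J)$, so Lemma 4.1 applies in the layers $k<n$. The $\eta$-marginals of the two states are stochastically ordered. A monotone coupling therefore gives
$$|\Delta(g)|\le\|g\|_\infty\sum_{y\in S}a_{y_d}\qquad\text{for every nonnegative function }g\text{ of }\eta|_S.\tag{4.2}$$
Let $\alpha_0<\dots<\alpha_n$ be the smallest sequence with $\alpha_k=\frac14\lambda_k\alpha_{k+1}$ for $k<n$ and $\alpha_k\ge a_k$ for $k\le n$. By Lemma 3.2, $\alpha_n\ge a_n\ge\frac12$.

For a site $x$, let $x^+$ be the site above it and $V_x$ the set of its other neighbours in $\mathbb L$. Put
$$G_x=\{V_x\cap D=\emptyset\},\qquad T_x=\{x\in D\}\setminus G_x.$$
Let $x\in\mathbb L_k$ and $k<j\le n$. Let $F$ be either an event depending on $\eta$ at no more than $2d$ sites of height at most $j$, or the event $\{\sigma_x=\sigma_y\}$ with $y\in V_x$. We claim that
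$$|\Delta(T_x\cap F)|\le Ce^{-(2d-3)K^{(k)}}\alpha_j=o(\lambda_k\alpha_j).\tag{4.3}$$
The equality holds because $d\ge3$, $K\ge J$ and $\kappa\le J/3$.

To prove the inequality, let $S_\ell$, for $k\le\ell<n$, be the cluster of $x$ in $D\cap\{y_d\le\ell\}$. By (3.2) it is almost surely finite in both states. Let $U_\ell$ be the set of sites of $D\cap\mathbb L_{\ell+1}$ adjacent to $S_\ell$. We stop at the first $\ell$ for which $|U_\ell|\le1$.

*Step 1: configurations that stop.* Let $\Gamma$ be $S_\ell$ with its holes in $\mathbb Z^d$ filled, and let $U=U_\ell$. The event that $T_x$ holds with given $\Gamma$ and $U$ has the form $G\cap I$, where $G=\{D\cap\partial^+\Gamma=U\}$. The event $I$ depends only on $\eta|_\Gamma$, and it forces the inner endpoints of $\partial\Gamma$ to lie in $D$.

On $G$, at most one boundary spin is nonzero. By symmetry of the nonzero colours, the conditional probability $\psi$ of $I\cap F$, given the spins outside $\Gamma$, does not depend on its colour. Thus $\mathbf 1_G\psi$ is a function of $\eta$ on $\partial^+\Gamma$ and at the sites of $F$. It is the same function for both states.

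If $U=\emptyset$, then $\psi\le Z^{\rm f}(\Gamma)/Z^{\rm o}(\Gamma)$ on $G$. If $U=\{z\}$, then $z$ has exactly one neighbour in $\Gamma$. Making $\sigma_z$ nonzero multiplies the numerator of $\psi$ by $(q-2+e^J)/(q-1)\le2$, and its denominator by at least $e^{-J}$. In both cases
$$\mathbf 1_G\psi\le2e^JZ^{\rm f}(\Gamma)/Z^{\rm o}(\Gamma).$$

Put $r=\ell-k$. The set $\Gamma$ has at least two sites in each layer $k+1,\dots,\ell$, and at least two sites of height at most $k$. Each of these $r+1$ parts contributes at least $4d-6$ horizontal bonds to $\partial\Gamma$. There are also at least two vertical bonds. So, for some $s\ge0$,
$$|\partial\Gamma|=2+(4d-6)(r+1)+s,\qquad\frac12\sum_{b\in\partial\Gamma}K_b\ge J+(2d-3)(K^{(k)}+rJ)+\frac{sJ}2.$$
There are at most $C^v$ pairs $(\Gamma,U)$ with $|\partial\Gamma|=v$. Also $\alpha_{\ell+1}\le(Ce^{(d-1)J})^r\alpha_j$. By (4.2) and Lemma 4.1, these configurations contribute to $|\Delta(T_x\cap F)|$ at most
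$$\alpha_j\,e^{-(2d-3)K^{(k)}}\sum_{r,s\ge0}C^{1+r+s}e^{-(d-2)rJ-sJ/2}\le Ce^{-(2d-3)K^{(k)}}\alpha_j.$$

*Step 2: configurations that do not stop.* Now $|U_\ell|\ge2$ for all $k\le\ell<n$. We construct a tree containing $x$, with at least two sites in each layer $k+1,\dots,n-1$ and at least two sites of height at most $k$.

Start with a chain of patches from $x$ to layer $n-1$. Let $i>k$ be the highest layer, if any, in which the current family has exactly one site. Choose a different site in $U_{i-1}$. Its patch is joined to the patch of $x$ by a chain whose other members lie below layer $i$. Add this chain up to its first meeting with the family, at a height $i'<i$.

All layers above $\max(i',k)$, up to $n-1$, now contain two sites. On repeating the operation, the attachments therefore occur at strictly decreasing heights, and each patch receives at most one. Finally, add the patch of a site of $V_x\cap D$ if it is missing. All degrees are at most $4$.

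Put $r=n-1-k$. By Proposition 3.1 and the count of trees, these configurations have probability at most
$$C^{1+r}e^{-(2d-3)(K^{(k)}+rJ)}$$
in either state. Since $\alpha_j\ge\alpha_{k+1}\ge\frac12(ce^{-(d-1)J})^r$, this is at most $Ce^{-(2d-3)K^{(k)}}\alpha_j$. This proves (4.3).

*Step 3: a recursion for $a_k$.* On $G_x$, the conditional probability of $x\in D$, given all other spins, is
$$p_1=\frac{q-2+e^J}{q-2+e^J+q/\lambda_k}=(1+o(1))\lambda_k\quad\text{if }x^+\in D,$$
$$p_0=\frac{q-1}{q-1+e^Jq/\lambda_k}=o(\lambda_k)\quad\text{if }x^+\notin D.$$
Together with (4.2) and (4.3), this gives, for $F$ of the first kind,
$$|\Delta(\{x\in D\}\cap F)|\le C\lambda_k\alpha_j.\tag{4.4}$$

Split the event $\{x^+\in D\}\setminus G_x$ according to the first site $y\in V_x$ that lies in $D$. Applying (4.4) at $y$, with $j=k+1$, shows that $\Delta$ of this event is $o(\alpha_{k+1})$. Therefore, for $k<n$,
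$$a_k=\Delta(T_x)+p_0\Delta(G_x)+(p_1-p_0)\Delta(G_x\cap\{x^+\in D\})=\lambda_ka_{k+1}+o(\lambda_k\alpha_{k+1}).$$
If $a_{k+1}=\alpha_{k+1}$ for some $k<n$, this gives $a_k>\alpha_k$, which is impossible. By minimality of the sequence, $a_0=\alpha_0$. This proves the first assertion.

For a surface bond we have the identity
$$\mathbf 1_{\sigma_x\ne\sigma_y}=\mathbf 1_{x\in D}+\mathbf 1_{y\in D}-\mathbf 1_{T_x\cap\{y\in D\}}-\mathbf 1_{T_x\cap\{\sigma_x=\sigma_y\}}.$$
The second assertion follows from (4.3) with $j=1$, since $\lambda_0\alpha_1=4a_0$. ∎

### 4.3 The phase diagram

We first compare an ordered surface with the frozen wall.

**Lemma 4.3.** *If $J_1\le J<J_c$ and $K\ge K_t(J)$, then $N(J,K,0)\ge N(J,J,J+1)\ge N^*(J)$.*

**Proof.** Consider the segment
$$\pi(u)=\Big(J,\;K_t(J)-\frac{3u}{4(d-1)},\;u\Big),\qquad0\le u\le J+1.$$
By Theorem 3.4 and (4.1), its surface coupling stays above $J$, and $\kappa=u/4+o(1)$. So all its points are admissible, with $\kappa\le J/3$.

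The function $\varphi(u)=m_0-\frac34e^{\rm o}$ is the limit of the $u$-derivatives of the convex functions $|\Sigma|^{-1}\ln Z^{\rm o}(\Omega)$. It is therefore nondecreasing. Hence $m_0\ge\varphi(0)\ge\frac14-\varepsilon$ along the segment, and by Lemma 3.2 the surface stays ordered.

We claim that $N(\pi(u))$ is nonincreasing. Otherwise $N(\pi(u_1))<N(\pi(u_2))$ for some $u_1<u_2$. By upper semicontinuity, there is a first $u_0>u_1$ with $N(\pi(u_0))\ge N(\pi(u_2))$. A limit state $\mu$ taken along $u\uparrow u_0$ then satisfies $1\le N(\mu)<N(\pi(u_0))$. Proposition 4.2 gives
$$\varphi(u_0)-\varphi(u_0-)=a_0-\tfrac34(2+o(1))a_0<0,$$
a contradiction. The lemma follows from the claim and monotonicity in the couplings. ∎

The next lemma separates successive transitions.

**Lemma 4.4.** *Let $n\ge1$ and $J_{n+1}\le J\le J_c$. If $0<J-J'<\frac1{4d}(\lambda/8)^n$, then $N(J',J',J+\frac12)\ge n+1$.*

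**Proof.** Suppose not, and fix $h\in[J,J+\frac12]$. Then $N(J',J',h)\le n<N(J,J,h)$. Let $J''\in(J',J]$ be the least value with $N(J'',J'',h)\ge n+1$. By (2.3), $J''\ge J_1$. So $(J'',J'',h)$ is admissible, with $\kappa\le\frac12+o(1)$, and all $\lambda_k\ge\lambda/2$ there.

A limit state taken from the left at $J''$ has thickness at most $n$. Hence $m_0$ jumps at $J''$ by at least $\frac12(\lambda/8)^n$. This follows from Proposition 4.2, or from Lemma 3.2 if that thickness is $0$. By monotonicity,
$$m_0(J,J,h)-m_0(J',J',h)\ge\tfrac12(\lambda/8)^n.$$
Integrating over $h\in[J,J+\frac12]$ contradicts (2.4). ∎

**Theorem 4.5.** *Let $h=0$, $n\ge1$ and $K_w=K_t(J_c)$.*

**(i)** *The sequence $J_n$ is strictly increasing, and $(c\lambda)^n\le J_c-J_n\le(C\lambda)^n\ln q$.*

**(ii)** *For $J_n\le J<J_{n+1}$ and every $K\ge K_t(J)$, the layers $k<n$ are ordered and the layers $k>n$ are disordered in $\mu^{\rm o}$.*

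**(iii)** *For $K\ge K_t(J_n)$ there is $J_n(K)\in[J_n,J_{n+1})$ such that $m_n\le\varepsilon$ for $J<J_n(K)$, and $m_n\ge1-\varepsilon$ for $J\ge J_n(K)$.*

**(iv)** *For $J=J_c$ and $K>K_w$, one has $\phi^{\rm f}=\phi^{\rm o}$, and $m_k\ge1-\varepsilon$ for all $k$.*

**Proof.** (i) Apply Lemma 4.4 with $J=J_{n+1}$. By (2.3), it gives $J_{n+1}-J_n\ge\frac1{4d}(\lambda/8)^n$. This proves strict monotonicity and the lower bound.

For the upper bound take $J=J_n$, an auxiliary field $h\ge J_c$, and $x\in\mathbb L_0$. Let $\mu$ and $\mu_c$ be the ordered states at $(J,J,h)$ and $(J_c,J_c,h)$. If the cluster of $x$ in $D$ reaches layer $n-1$, it contains a chain of patches of total contour length at least $(2d-2)n$. By Proposition 3.1, this has $\mu$-probability at most $(C\lambda)^n$. Otherwise the cluster is finite, so
$$\mu(x\in D)\le(C\lambda)^n+\sum_\Gamma\psi_J(\Gamma)\,\mu(\eta\equiv1\text{ on }\partial^+\Gamma\cap\mathbb L).$$
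The sum runs over filled sets $\Gamma\ni x$ below layer $n-1$. The factor $\psi_J(\Gamma)$ is the probability, in the ordered measure on $\Gamma$, that the filled cluster of $x$ equals $\Gamma$.

The same sum at $J_c$ is at most $\mu_c(x\in D)$, and its boundary probabilities are no smaller. Furthermore $\psi_{J_c}(\Gamma)\ge\psi_J(\Gamma)e^{-2d|\Gamma|(J_c-J)}$. Since $\kappa\ge h-J_c-1$, Lemma 4.1 gives $\psi_J(\Gamma)\le e^{-(h-J_c)}(Ce^{-J/2})^{|\partial\Gamma|}$. Therefore
$$\mu(x\in D)-\mu_c(x\in D)\le(C\lambda)^n+2d(J_c-J)\sum_\Gamma|\Gamma|\psi_J(\Gamma)\le(C\lambda)^n+o(1)(J_c-J)e^{-(h-J_c)}.$$
Use this bound for $h\le(n+4)\ln q$, and $\mu(x\in D)\le q^4e^{-h}$ for larger $h$. Then (2.4) gives
$$J_c-J\le(n+4)(C\lambda)^n\ln q+q^{-n}+o(1)(J_c-J),$$
which proves the upper bound.

(ii) This is Lemma 4.3 combined with (2.3).

(iii) Let $J_n(K)$ be the least $J$ with $N(J,K,0)\ge n+1$. By (2.3), $J_n(K)\ge J_n$. For $J'$ slightly below $J_{n+1}$, Lemmas 4.3 and 4.4 give
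$$N(J',K,0)\ge N(J',J',J'+1)\ge n+1.$$
Hence $J_n(K)<J_{n+1}$. Layer $n$ is disordered for $J<J_n$ by (2.3), and for $J_n\le J<J_n(K)$ by (ii) and the definition of $J_n(K)$. Lemma 3.2 gives the bounds on $m_n$.

(iv) Take sequences $J'\uparrow J_c$ and $K'\uparrow K$, strictly from below, along which $\mu^{\rm o}_{J',K'}$ converges to a limit state $\mu$. Eventually $K'\ge K_t(J')$. By (i) and (ii), every layer of $\mu$ is ordered. By (3.2), all clusters of $D$ are then finite.

So every finite set is almost surely enclosed in a shell of spins $0$. Conditioning on the outermost such shell in a large box shows that $\mu=\mu^{\rm o}_{J_c,K}$. This gives the bound on $m_k$.

By Lemma 2.2 and monotonicity, $\phi^{\rm o}_{J',K'}(b)\le\phi^{\rm f}_{J_c,K}(b)$ for every bond. Passing to the limit with (2.1) gives $\phi^{\rm o}_{J_c,K}(b)\le\phi^{\rm f}_{J_c,K}(b)$. Since $\phi^{\rm f}$ is stochastically dominated by $\phi^{\rm o}$, the two measures coincide. ∎

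If $K>K_w$, then $K\ge K_t(J_n)$ for all large $n$. Corollary 1.1 therefore follows from Theorems 3.4 and 4.5 and Lemma 3.2.

## Appendix: Proof of Proposition 3.1

We work first on $(\mathbb Z/L\mathbb Z)^{d-1}\times\{0,\dots,M\}$, with $L$ even and large, spins $0$ above the top layer, and an extra field $s>0$ at every site. Call this measure $\nu$. We use two known results.

*The chessboard estimate* [FILS, Bi]. The measure $\nu$ is reflection positive in the vertical hyperplanes of sites. For each horizontal position $t$, let $A_t$ be an event in the block $(t+\{0,1\}^{d-1})\times\{0,\dots,M\}$. Let $A_t^*$ be the intersection of its images under the group generated by these reflections. Then
$$\nu\Big(\bigcap_tA_t\Big)\le\prod_t\nu(A_t^*)^{1/L^{d-1}}.$$

*The $2r$ functions theorem* [RS, AK]. Given $0$–$1$ configurations $\eta^1,\dots,\eta^r$ on a finite set, let $\eta^{(1)}\ge\dots\ge\eta^{(r)}$ be their sitewise decreasing rearrangement. Suppose nonnegative functions satisfy $\prod_jf_j(\eta^j)\le\prod_jg_j(\eta^{(j)})$ for all choices of the configurations. Then $\prod_j\sum_\eta f_j(\eta)\le\prod_j\sum_\eta g_j(\eta)$.

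We may assume that $B$ contains no bond in both orientations. Let $B_t$ be its part in block $t$, and $B^*$ the union of the reflected images of $B_t$. We show that
$$\nu(E_{B^*})\le\exp\Big\{-\frac12\sum_{b\in B^*}K_b\Big\}.\tag{A.1}$$

Since $\eta_x\eta_y=\frac12(\eta_x+\eta_y-|\eta_x-\eta_y|)$, formula (2.2) can be written
$$\nu(\eta)=W(\eta)\exp\Big\{-\frac12\sum_{\langle x,y\rangle\text{ horizontal}}K_{xy}|\eta_x-\eta_y|\Big\},$$
with $\ln W$ supermodular. Sorting by repeated pairwise maxima and minima gives $\prod_jW(\eta^j)\le\prod_jW(\eta^{(j)})$.

Let $B^1,\dots,B^r$, with $r=2^{d-1}$, be the translates of $B^*$ by the vectors of $\{0,1\}^{d-1}$. The set $B^*$ has period $2$, and a unit translation in any horizontal direction reverses its bonds of that direction. So each bond $b=\langle x,y\rangle$ occurs among the $B^j$ equally often in its two orientations, say $c_b$ times in each. If $\eta^j\in E_{B^j}$ for all $j$, then
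$$\sum_j|\eta^{(j)}_x-\eta^{(j)}_y|=\Big|\sum_j(\eta^j_x-\eta^j_y)\Big|\le\sum_j|\eta^j_x-\eta^j_y|-2c_b.$$
Since $\sum_b2c_bK_b=r\sum_{b\in B^*}K_b$, it follows that
$$\prod_j\nu(\eta^j)\,\mathbf 1_{E_{B^j}}(\eta^j)\le\exp\Big\{-\frac r2\sum_{b\in B^*}K_b\Big\}\prod_j\nu(\eta^{(j)}).$$
The $2r$ functions theorem and translation invariance give (A.1).

Each bond of $B_t$ has $L^{d-1}/2^{d-2}$ images, and distinct bonds of $B_t$ have distinct images. Each horizontal bond lies in $2^{d-2}$ blocks. The chessboard estimate and (A.1) thus give $\nu(E_B)\le\exp\{-\frac12\sum_{b\in B}K_b\}$.

It remains to pass to $\mu^{\rm o}$. As $L\to\infty$, any limit of $\nu$ is a translation invariant Gibbs state of the slab. Its $\eta$-marginal is dominated by that of the ordered slab state. For all but countably many $s$, the slab pressure is differentiable in $s$. The two marginals then have the same density, and so they coincide.

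Let $s\downarrow0$ through such values, and then let $M\to\infty$. The $\eta$-marginal decreases to that of $\mu^{\rm o}$, which proves the bound for $\mu^{\rm o}$. Since $E_B$ is local, the bound passes to all limit states. ∎

## References

[AK] R. Aharoni, U. Keich, A generalization of the Ahlswede–Daykin inequality, *Discrete Math.* **152** (1996).

[Ba] A. G. Basuev, Ising model in half-space: a series of phase transitions in low magnetic fields, *Teor. Mat. Fiz.* **153** (2007), 220–261.

[Bi] M. Biskup, Reflection positivity and phase transitions in lattice spin models, *Lecture Notes in Math.* **1970** (2009).

[Bo] T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Relat. Fields* **135** (2006).

[CGL] J. Chen, R. Gheissari, E. Lubetzky, Logarithmic delocalization of low temperature 3D Ising and Potts interfaces above a hard floor, preprint.

[Ch] L. Chayes, Percolation and ferromagnetism on $\mathbb Z^2$: the $q$-state Potts cases, *Stochastic Process. Appl.* **65** (1996).

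[CM] F. Cesi, F. Martinelli, On the layering transition of an SOS surface interacting with a wall I, *J. Stat. Phys.* **82** (1996).

[DGO] M. Dober, A. Glazman, S. Ott, Discontinuous transition in 2D Potts II, arXiv:2604.21669.

[DLR1] C. Dobrovolny, L. Laanait, J. Ruiz, Surface transitions of the semi-infinite Potts model I: the high bulk temperature regime, *J. Stat. Phys.* **114** (2004), 1269–1302.

[DLR2] C. Dobrovolny, L. Laanait, J. Ruiz, Surface transitions of the semi-infinite Potts model II: the low bulk temperature regime, arXiv:cond-mat/0501234.

[DM] E. I. Dinaburg, A. E. Mazel, Layering transition in SOS model with external magnetic field, *J. Stat. Phys.* **74** (1994).

[FILS] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Phase transitions and reflection positivity I, *Commun. Math. Phys.* **62** (1978).

[FP] J. Fröhlich, C.-E. Pfister, Semi-infinite Ising model II: the wetting and layering transitions, *Commun. Math. Phys.* **112** (1987), 51–74.

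[GKPPS] T. S. Gunaratnam, D. Krachun, C. Panagiotis, R. Panis, F. Severo, Supercritical sharpness for the random cluster representation of real-valued spin models, arXiv:2608.18045.

[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[Hä] O. Häggström, Positive correlations in the fuzzy Potts model, *Ann. Appl. Probab.* **9** (1999).

[KS] R. Kotecký, S. B. Shlosman, First-order phase transitions in large entropy lattice models, *Commun. Math. Phys.* **83** (1982).

[La] H. Lacoin, Wetting and layering for Solid-on-Solid II, arXiv:1712.03736.

[Li] R. Lipowsky, The semi-infinite Potts model: a new low temperature phase, *Z. Phys. B* **45** (1982).

[LMMRS] L. Laanait, A. Messager, S. Miracle-Solé, J. Ruiz, S. Shlosman, Interfaces in the Potts model I, *Commun. Math. Phys.* **140** (1991).

[RS] Y. Rinott, M. Saks, Correlation inequalities and a conjecture for permanents, *Combinatorica* **13** (1993).

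[Ti] Á. Timár, Boundary-connectivity via graph theory, *Proc. Amer. Math. Soc.* **141** (2013).
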